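# Hyperelliptic curves in characteristic two: stable cohomology and Cohen–Lenstra moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a finite abelian $\ell$-group, with $\ell$ odd. We prove that the moduli stack of hyperelliptic curves of genus $g$ with an unramified $A$-cover has the same $\mathbb Z_\ell$-cohomology in characteristics $2$ and $0$, in a range of degrees growing linearly with $g$. We deduce that the $A$-moment of the class groups of quadratic extensions of $\mathbb F_q(x)$ has the Cohen–Lenstra value, with a power-saving error, for every sufficiently large fixed power $q$ of $2$. The main step is a homological stability theorem for these wildly ramified Hurwitz spaces.

## 1. Introduction

The stack $\mathcal H_g$ of smooth hyperelliptic curves of genus $g\ge2$ is smooth over $\mathbb Z$. Bertin [Be] presented its fibre in characteristic $2$ as a quotient of the space of equations $y^2+ay=b$. He found the same Picard group as in characteristic $0$, although the covers are wildly ramified and the stable compactification is singular. Not every invariant survives in this way. Bergström [Bg] showed that the number of $\mathbb F_q$-points of $\mathcal H_{3,6}$ is given by different polynomials for even and odd $q$.

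The comparison matters for the Cohen–Lenstra heuristics. For odd $q$, Ellenberg, Venkatesh and Westerland [EVW] proved homological stability for the relevant Hurwitz spaces. They obtained the predicted moments of class groups when first $g\to\infty$ and then $q\to\infty$. Landesman and Levy [LL] computed the stable homology, and so obtained each moment for every fixed sufficiently large odd $q$. Ma [Ma] has improved their error terms.

These works compute over $\mathbb C$ and transfer the answer by a tame compactification, so they exclude characteristic $2$. The group $\mathbb Z/3$ can be approached differently, by counting cubic extensions [BSW]. For other nontrivial groups of odd order I know of no earlier computation of the moment for a fixed even $q$, nor of a homological stability theorem for the corresponding spaces.

Fix an odd prime $\ell$ and a finite abelian $\ell$-group $A$. Let $\mathcal H_g(A)\to\mathcal H_g$ be the finite étale cover, over $\mathbb Z[1/\ell]$, that classifies a curve together with an element of its $H^1(-,A)$.

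**Theorem A.** *There is a constant $C_A$ such that the specialization map*
$$H^i(\mathcal H_g(A)_{\overline{\mathbb Q}_2},\mathbb Z_\ell)\longrightarrow H^i(\mathcal H_g(A)_{\overline{\mathbb F}_2},\mathbb Z_\ell)$$
*is an isomorphism for $g\ge C_A(i+1)$. In this range both groups are finite if $i>0$.*

For a quadratic extension $E/\mathbb F_q(x)$, let $\mathcal O_E$ be the integral closure of $\mathbb F_q[x]$ in $E$.

**Theorem B.** *There are $q_0,\theta>0$, depending only on $A$, with the following property. Fix a power $q>q_0$ of $2$ and put $\omega=|(\wedge^2A)[q-1]|$. Let $E$ range over the separable quadratic extensions of $\mathbb F_q(x)$ of genus $g$.*

1. *The average of $|\mathrm{Sur}(\mathrm{Pic}^0(E),A)|$ is $\omega+O(q^{-\theta g})$. This remains true if $\infty$ is required to be split, inert, or ramified.*
2. *The average of $|\mathrm{Sur}(\mathrm{Cl}(\mathcal O_E),A)|$ is $\omega+O(q^{-\theta g})$ in the inert and ramified families, and $\omega/|A|+O(q^{-\theta g})$ in the split family.*

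*The implied constants depend on $A$ and $q$.*

If $\ell\nmid q-1$, these are the Cohen–Lenstra moments $1$ and $1/|A|$. As in [LL], $q_0$ depends on $A$. Our method needs $|A|$ to be a prime power, whereas [LL] allows any odd order when $q$ is odd.

**Method.** The split covers $y(y+a)=0$ form a subvariety cut out by $m$ equations in a $2m$-dimensional space of covers. Near it the family factorizes (§2), which makes its homology an algebra (§3). Artin's vanishing theorem bounds the generators and relations of this algebra, and stability follows (§4). To compare the stable values, we degenerate $A$ to the group scheme $\alpha_\ell^r$. This reduces the problem to polynomial coefficients, which can be treated by interpolation (§§5–6).

The principle that a vanishing line for indecomposables implies stability comes from [EVW, GKRW, RW]. The encoding of graded algebras by sheaves on $\mathrm{Sym}\,\mathbb A^1$ is in the spirit of [KS]. Section 5 uses Vassiliev's method [Va]. The theorem of Landesman and Levy is used only in §7.

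**Conventions.** Fix a power $n>1$ of $\ell$ that kills $A$. Put $\Lambda=\mathbb Z/n$ and $F=\mathbb F_\ell$. Let $K=\overline{\mathbb Q}_2$, with valuation ring $\mathcal O$ and residue field $k$. Tate twists are trivialized until §7.

Let $\mathcal E$ be a constructible complex of $F$-sheaves on a smooth $\mathcal O$-stack $Y$. Smooth base change gives
$$\mathrm{Ext}^d_{Y_K}(\mathcal E,F)\ \cong\ \mathrm{Ext}^d_{Y}(\mathcal E,F)\longrightarrow\mathrm{Ext}^d_{Y_k}(\mathcal E,F).\tag{1.1}$$
We write the dual map as $\mathrm{sp}:H_d(Y_k;\mathcal E)\to H_d(Y_K;\mathcal E)$. If $Y$ is a separated scheme of relative dimension $N$, then $H_d=H_c^{2N-d}$, and $\mathrm{sp}$ is the usual cospecialization map on compactly supported cohomology.

## 2. Double covers near a split cover

Let $X_m\cong\mathbb A^{2m}$ be the space of pairs $(a,b)$ of polynomials in $x$, with $a$ monic of degree $m$ and $\deg b<m$. Let $C\to X_m$ be the affine curve $y^2+ay=b$. Let $j:U_m\hookrightarrow X_m$ be the locus of smooth fibres, and put
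$$P_m=\{b=0\}=\mathrm{Sym}^m\mathbb A^1.$$
The completed curve $\overline C$ has genus $m-1$. It is étale over $\infty\in\mathbb P^1$, with sections $\infty_+$ and $\infty_-$ at which $y/x^m=0$ and $-1$.

The branch divisor $\mathrm{Br}=\{a^2+4b=0\}\subset\mathbb A^1\times X_m$ is finite over $X_m$. Let $\mathcal B_m$ be the direct image of $F$ from $\mathrm{Br}$. Over $K$, the polynomial $a^2+4b$ identifies $U_m$ with the configuration space $\mathrm{Conf}_{2m}$. A point $(x,y)$ is a singular point of a fibre exactly when
$$a(x)=-2y,\qquad b(x)=-y^2,\qquad b'(x)=a'(x)y.\tag{2.1}$$
The first two equations describe the ramification points.

Suppose that $a$ is monic of degree $m$ and $\deg b<2m$. Solving for coefficients from the top down, one finds a unique $\alpha$ of degree $<m$ such that $(a+2\alpha,\ b-a\alpha-\alpha^2)$ lies in $X_m$. We call this pair the normal form of $(a,b)$. Define $\mu:X_{m_1}\times X_{m_2}\to X_{m_1+m_2}$ by taking the normal form of
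$$(a_1a_2,\ \ a_1^2b_2+a_2^2b_1+4b_1b_2).$$
This operation multiplies the polynomials $a^2+4b$. It is therefore associative and commutative over $\mathbb Q$, and hence over $\mathbb Z$.

**Lemma 2.1.** *Let $s=\sum m_ix_i$ be a geometric point of $P_m$, with the $x_i$ distinct. Then $\mu:\prod X_{m_i}\to X_m$ is étale at $(m_ix_i)_i$. Let $S$ be the common strict henselization.*

*Over the strict henselization of $\mathbb A^1_S$ at $x_i$, the curve $C$ is isomorphic to the curve $C_i$ from the $i$-th factor, compatibly with the branches $y=0$ of the closed fibres. On $S$, the objects $U_m,P_m,\mathcal B_m$ correspond to $\prod U_{m_i},\prod P_{m_i},\bigoplus\mathcal B_{m_i}$.*

*Proof.* It suffices to treat two factors, at a point where $a_1,a_2$ are coprime and $b_1=b_2=0$. On $P_{m_1}\times P_{m_2}$, the map $\mu$ is multiplication of polynomials, which is étale there. In the normal direction its derivative is
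$$(b_1,b_2)\mapsto a_1^2b_2+a_2^2b_1\pmod{a_1a_2},$$
which is bijective by the Chinese remainder theorem.

Near a root of $a_1$, Hensel's lemma gives a solution of $y_2^2+a_2y_2=b_2$ that vanishes on the closed fibre. Since $2y_2+a_2$ is a unit there, the substitution $y=y_1(2y_2+a_2)+a_1y_2-\alpha$ gives the required isomorphism. The last assertion follows because the branch and singular loci are finite over $S$. ∎

**Lemma 2.2.** *Let $Y$ be an affine space over a strictly henselian local ring in which $\ell$ is invertible, and let $\mathbb G_m$ act on $Y$ with positive weights. Suppose $\mathcal K\in D^+(Y,F)$ has equivariant cohomology sheaves. Then $R\Gamma(Y,\mathcal K)$ is the stalk of $\mathcal K$ at the origin of the closed fibre.*

*Proof.* We may assume that $\mathcal K$ is a sheaf vanishing on the zero section. The action extends to $\mathrm{act}:\mathbb A^1\times Y\to Y$. Equivariance gives a map $\mathrm{act}^*\mathcal K\to\mathrm{pr}^*\mathcal K$ that is the identity over $1$ and zero over $0$. By homotopy invariance, the identity of $H^*(Y,\mathcal K)$ is zero. ∎

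For $m\ge1$, let $W_m$ be the lisse sheaf on $U_m$ whose stalk at $u$ classifies $\Lambda$-torsors on $C_u$ trivialized at the tangential base points that $1/x$ defines at $\infty_\pm$. Explicitly, the torsor becomes unramified at infinity after adjoining $x^{1/n}$, and it is trivialized at the two points there.

The sheaf $W_m$ is free of rank $2m$. Changing the trivialization at $\infty_+$ gives a section $e$. Monodromy around $\infty_+$ gives a map $\rho:W_m\to\Lambda$. We have
$$W_m/\Lambda e=H^1(C_u,\Lambda),\qquad \ker\rho=H^1_c(C_u,\Lambda),\qquad V:=\ker\rho/\Lambda e=H^1(\overline C_u,\Lambda).$$

The sheaf $W_m$ is equivariant for translations of $x$ and for the action $x\mapsto\lambda^nx$ of $\mathbb G_m$. The subgroup $\mu_n$ acts trivially on $U_m$. Its generator acts on $W_m$ by $w\mapsto w\pm2\rho(w)e$.

**Lemma 2.3.** *The sheaf $W_m$ has a symplectic form with $\rho=\langle e,-\rangle$. Over both $K$ and $k$, its monodromy group is the full stabilizer $\Gamma_m$ of $e$ in $\mathrm{Sp}_{2m}(\Lambda)$.*

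*Proof.* Over $\mathbb C$, regard $C_u$ as a surface with two boundary circles, and join them by a band. Then $W_m$ is the $H^1$ of the resulting surface of genus $m$. This gives the form, which extends over $\mathcal O$.

The standard braids act by transvections along a chain $\delta_1,\dots,\delta_{2m-1}$, which is a basis of $e^\perp$. For $m=1$ this proves the claim over $K$. For $m\ge2$, the first $2m-2$ vectors span a nondegenerate module $V_0$, and their transvections generate $\mathrm{Sp}(V_0)$ because $n$ is odd [AC]. Also $\delta_{2m-1}=v\pm e$ with $v\in V_0$ primitive. The quotient of the transvections along $v\pm e$ and $v$ lies in the Heisenberg group $\ker(\Gamma_m\to\mathrm{Sp}(V))$, and its $\mathrm{Sp}(V_0)$-conjugates generate that group. This proves the claim over $K$.

The locus $(X_m\setminus U_m)_k$ is irreducible. Indeed, for $m\ge2$ the equations (2.1) define an affine-space bundle over the $(x,y)$-plane, and for $m=1$ the locus is $b=0$. By Lemma 2.1, near a reduced divisor in $P_m$ the complement of $U_m$ is $b_1\cdots b_m=0$. So $X_m\setminus U_m$ is a divisor smooth over the base, away from a subset of codimension at least $2$ in the special fibre.

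Descend the $\Gamma_m$-torsor of frames of $W_m$ to the ring of integers of a finite extension of $\mathbb Q_2^{\rm nr}$. By Lemma 2.2 it stays connected over the strict henselization of $X_m$ at the origin. Let $S'$ be the normalization of that henselization in the torsor. It is a normal excellent local scheme.

By Abhyankar's lemma [SGA1, XIII.5], $S'_k$ is regular in codimension one. Grothendieck's connectedness theorem [SGA2, XIII.2.1] says that a hypersurface in the spectrum of a complete local domain cannot be disconnected by removing a subset of codimension at least $2$ in it. Hence $S'_k$ is irreducible, and the torsor is connected over $k$. ∎

In the situation of Lemma 2.1, over $k$, $\mathcal O$ or $K$, let $S^\circ\subset S$ be the preimage of $U_m$. A *chart* at $s$ is an isometry $W_m\cong\bigoplus W_{m_i}$ on $S^\circ$ that takes $e$ to $\sum e_i$.

**Proposition 2.4.** *Charts exist. Any two differ by a gauge transformation*
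$$w\mapsto w+\sum_{i,j}t_{ij}\,\rho_j(w)\,e_i,\qquad t_{ij}=t_{ji}\in\Lambda.\tag{2.2}$$

*Proof.* Since $S^\circ$ is normal, it suffices to work Galois-equivariantly at a geometric generic point $\eta$. Let $\Psi$ be the restriction to $C_s$ of $R(C_\eta\to C_S)_*\Lambda$. By local acyclicity, $\Psi=\Lambda$ on the smooth locus of $C_s$. Proper base change for $\overline C$, together with relative purity along $\infty_\pm$, gives $R\Gamma(C_\eta,\Lambda)=R\Gamma(C_s,\Psi)$.

Let $\mathcal G$ be the direct image of $\Psi$ on $\mathbb A^1_s$. Away from the $x_i$ it is the constant sheaf $\Lambda^2$. Choose a geometric generic point $\xi$ of $\mathbb A^1_s$, and specializations of $\xi$ to each $x_i$. Restriction gives a map
$$\mathrm{fib}\big(R\Gamma(\mathbb A^1_s,\mathcal G)\to\mathcal G_\xi\big)\longrightarrow\bigoplus_i\mathrm{fib}\big(\mathcal G_{x_i}\to\mathcal G_\xi\big).\tag{2.3}$$
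The corresponding map is an isomorphism for constant sheaves and for complexes supported on the $x_i$. Hence (2.3) is an isomorphism.

The $H^1$ of the left side classifies torsors on $C_\eta$ trivialized on the two Milnor fibres over $\xi$. To identify it with $W_m$, also specialize $\xi$ to infinity on the $x^{1/n}$-line. The torsors extend over the two Milnor fibres at that point, which are acyclic. So trivializations over $\xi$ correspond to trivializations at the tangential base points.

By Lemma 2.1, the $i$-th summand on the right is the same for $C$ as for $C_i$. Applying (2.3) to $C$ and to each $C_i$ therefore gives $W_m\cong\bigoplus W_{m_i}$. By construction $e=\sum e_i$. Also $\rho=\sum\rho_i$, because the local monodromies on the branch $y=0$ of $C_s$ add up to zero.

By Lemmas 2.2 and 2.3, the monodromy group on $S^\circ$ is $\prod\Gamma_{m_i}$. The invariants of $W_{m_i}$ are $\Lambda e_i$, and its coinvariants are given by $\rho_i$. An endomorphism of $W_{m_i}$ that commutes with the transvections in $\Gamma_{m_i}$ is scalar on $e_i^\perp$. It follows that the equivariant endomorphisms of $\bigoplus W_{m_i}$ fixing $\sum e_i$ are the maps (2.2) with an arbitrary matrix $t$. Such a map is an isometry exactly when $t$ is symmetric.

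The form of $W_m$ differs from the direct sum form by one of these endomorphisms. Thus the difference of the two forms is an alternating combination of the $\rho_i\otimes\rho_j$. Since $2$ is invertible, a map (2.2) with $t$ antisymmetric removes it. ∎

## 3. The homology algebra

Fix $h\ge0$ and put
$$\mathcal T_m=\bigoplus_i\wedge^i(\mathcal B_m^{\oplus h})[i].$$
This factor is needed only to pass from $U_m$ to $\mathcal H_g$. In Lemma 2.1, $\mathcal T_m$ is canonically $\boxtimes\,\mathcal T_{m_i}$.

Work over $k$ or $K$. Let $L$ be a representation of $\Gamma_m$ over $F$, let $L(W_m)$ be the associated sheaf, and put $\mathcal E=L(W_m)\otimes\mathcal T_m$. Restrict the cohomology of $R\mathcal Hom(j_!\mathcal E,F)$ to its stalk at $s=\sum m_ix_i$. Compute that stalk using a chart and Lemma 2.2, scaling the $i$-th factor about $x_i$. Dualizing gives
$$H_*\Big(\prod U_{m_i};\,L\big(\textstyle\bigoplus W_{m_i}\big)\otimes\boxtimes\,\mathcal T_{m_i}\Big)\longrightarrow H_*(U_m;\mathcal E).\tag{3.1}$$

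**Lemma 3.1.** *The maps (3.1) do not depend on the $x_i$ or on the chart. They are symmetric and transitive. They commute with $\mathrm{sp}$ and with connecting homomorphisms in $L$.*

*Proof.* A chart spreads to an étale neighbourhood of $s$. The resulting map is locally constant as the $x_i$ move, by translation invariance on each factor. The space of distinct $x_i$ is connected, so the possible maps form one orbit of the abelian gauge group. At a nearby point where the clusters split further, a composite of charts is a chart. Thus a composite of maps (3.1) is again such a map.

The transvections along $e$ act trivially on $H_*(U_m;\mathcal E)$, because they come from $\mu_n$ and $\mathbb G_m$ is connected. The same holds on each factor of a product.

The gauge group is generated by the transvections along the $e_i$ and the $e_i+e_j$. Those along $e_i$ act trivially on the source. One map in the orbit factors through the product in which $U_{m_i}\times U_{m_j}$ is replaced by $U_{m_i+m_j}$, and the transvections along $e_i+e_j$ fix that map. Since the group is abelian, they fix the whole orbit. So the orbit is a single map.

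Symmetry and transitivity follow. The construction is natural in the derived category. It can also be made over $\mathcal O$ and then restricted to $k$ and $K$. This proves the last assertion. ∎

Let $G$ be one of the finite group schemes $A$ or $\alpha_\ell^r$ over $F$. Its group algebra $H=F[G]$ is local, with augmentation ideal $I$. Put
$$L_m=F[W_m\otimes G],\qquad \mathcal E_m=L_m\otimes\mathcal T_m,\qquad M_{m,d}=H_d(U_m;\mathcal E_m),$$
with $W_0=0$. We call $m$ the *weight* and $d$ the *degree*. The functor $W\mapsto F[W\otimes G]$ takes direct sums to tensor products. So (3.1) makes $M=\bigoplus M_{m,d}$ a graded-commutative algebra, and its multiplication is invariant under gauge transformations. Write $M_d$ for the part of degree $d$ and $M_+$ for the part of positive weight.

The ring $M_0=\bigoplus_m(L_m)_{\Gamma_m}$ is generated in weight $1$. It does not depend on $h$. By Lemma 2.3 it is the same over $k$ and $K$.

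The group scheme $G$ acts on $L_m$ by translation along $e$. Its Cartier dual $G^\vee$ acts by multiplication by characters pulled back along $\rho$. These actions commute because $\rho(e)=0$. Thus $Q=G\times G^\vee$ acts on the algebra $M$.

The map $w\mapsto w+\rho_j(w)e_i$ acts on $\bigotimes M_{m_i,*}$ through the canonical element of $H\otimes H^\vee$, with $H$ acting on factor $i$ and $H^\vee$ on factor $j$. That element lies in $1+I\otimes H^\vee$. This has two consequences.

**(G1)** Gauge transformations commute with multiplication of any one factor by a $Q$-invariant element.

**(G2)** Filter $M$ increasingly by the annihilators of $I^{p+1}$, for $p\ge0$. This is a finite multiplicative filtration. Gauge transformations preserve the induced filtration on tensor products and act trivially on its associated graded.

Let $N$ be the associated graded algebra for the filtration in (G2).

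A finitely generated commutative algebra is finite over its invariants under a finite group scheme. Hence $M_0$ is finite over $F[z_1,\dots,z_p]$, where $p=\dim M_0$ and the $z_\alpha$ are homogeneous $Q$-invariant elements of positive weights $\kappa_\alpha$. Choose an integer $c\ge1$, at least as large as every $\kappa_\alpha$, such that the Koszul homology of $N_0$ with respect to the $z_\alpha$ vanishes in weights $>c$. These choices do not depend on $h$ or on the characteristic.

## 4. Homological stability

**Theorem 4.1.** *The following hold over $k$ and over $K$.*

1. *Every $M_d$ is a finitely generated $M_0$-module.*
2. *Suppose $\dim M_0=1$, and write $z=z_1$ and $\kappa=\kappa_1$. Then $z:M_{m-\kappa,d}\to M_{m,d}$ is bijective for $m>c(12d+1)$.*

Say that a complex has *depth* $\ge r$ if its perverse cohomology vanishes in degrees $<r$. We use these standard facts [BBD, §§4.1–4.2].

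- A lisse sheaf on a smooth variety of dimension $r$ has depth $\ge r$.
- Lower bounds for depth are preserved by extensions, by $i^!$ for a closed immersion $i$, and by $f_!$ for $f$ quasi-finite and affine. They add under $\boxtimes$.
- Restriction to the zero locus of one function lowers depth by at most $1$.

Put
$$\mathcal F_m=R\mathcal Hom(j_!\mathcal E_m,F)\big|_{P_m},$$
and let $\mathcal M^d_m$ be its $d$-th cohomology sheaf. The complex $j_!\mathcal E_m$ lies in degrees $\le0$ on a smooth variety of dimension $2m$. By duality, $R\mathcal Hom(j_!\mathcal E_m,F)$ has depth $\ge2m$. Since $P_m$ is cut out by $m$ equations,
$$\operatorname{depth}\mathcal F_m\ge m.\tag{4.1}$$

Stratify $P_m$ by multiplicities. Up to universal homeomorphism, a stratum of divisors with $r$ distinct points is smooth and affine of dimension $r$. By §§2–3 and the Künneth formula, $\mathcal M_m^d$ is lisse on each stratum. Its stalk at $\sum m_ix_i$ is the dual of the degree $d$ part of $\bigotimes M_{m_i,*}$, canonically up to gauge. Its cospecialization maps are dual to multiplication, again up to gauge. We will specify sections, subsheaves and maps of these constructible sheaves by data on geometric stalks compatible with cospecialization.

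**Lemma 4.2.** *Let $\beta\ge0$. Suppose the Koszul homology of $N_d$ vanishes in weights $>\beta d$ for $1\le d\le D$. Then $\mathcal M^D_m$ has depth $\ge(m-\beta D)/c$.*

*Proof.* Let $R$ be a graded-commutative algebra with a weight grading, finite-dimensional in each weight and equal to $F$ in weight $0$. There is a sheaf $\mathcal S_m(R)$ on $P_m$ with stalk $(\bigotimes R_{m_i})^\vee$ at $\sum m_ix_i$ and with cospecializations dual to multiplication. To construct it, use this rule on the poset of diagonals of $\mathbb A^m$, push forward to $P_m$, and take $\mathfrak S_m$-invariants.

By (G2), $\mathcal M_m^D$ has a finite filtration whose associated graded is the degree $D$ part $\mathcal S^D_m(N)$. We prove the bound for this sheaf by induction on $m$. The case $m=0$ is clear.

Apply $\mathcal S_m$ to the Koszul algebra $N\otimes\wedge(\epsilon_1,\dots,\epsilon_p)$, where $d\epsilon_\alpha=z_\alpha$, and take the part of $N$-degree $D$. This gives a complex $\mathcal K^0\to\mathcal K^1\to\cdots$ with $\mathcal K^0=\mathcal S_m^D(N)$.

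Its stalk cohomology at a divisor with $r$ distinct points is dual to a tensor product of $r$ Koszul homology groups. It therefore vanishes unless $m\le\beta D+cr$. Filtering by strata shows that $\mathcal K^\bullet$ has depth $\ge(m-\beta D)/c$.

Let $\mathrm{sgn}_a$ be the sign local system on the reduced divisors in $P_a$, extended by zero. It has depth $\ge a$. The sheaf $\mathcal K^a$ is the sum, over $\sum a_\alpha=a$, of the direct images of
$$\mathrm{sgn}_{a_1}\boxtimes\cdots\boxtimes\mathrm{sgn}_{a_p}\boxtimes\mathcal S^D_{m-\sum\kappa_\alpha a_\alpha}(N)$$
under the finite maps $(s_1,\dots,s_p,s)\mapsto s+\sum\kappa_\alpha s_\alpha$. Here $s_\alpha$ records the points that carry $\epsilon_\alpha$. For $a\ge1$, induction gives
$$\operatorname{depth}\mathcal K^a\ge a+\frac{m-ca-\beta D}{c}=\frac{m-\beta D}{c}.$$
Finally, $\mathcal K^0$ is an iterated extension of $\mathcal K^\bullet$ and the $\mathcal K^a[1-a]$ with $a\ge1$. ∎

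**Lemma 4.3.** *Let $D\ge1$ and $\beta\ge c$. Assume the hypothesis of Lemma 4.2 in degrees $<D$, and let $m\ge\beta(D-1)+5c$.*

1. *Multiplication $(M_+\otimes M_+)_{m,D}\to M_{m,D}$ is surjective.*
2. *Let $\psi$ be a linear map on $(M_+\otimes M_+)_{m,D}$. Suppose it is graded symmetric and gauge invariant, and that $\psi(uv\otimes w)=\psi(u\otimes vw)$ for $u,v,w\in M_+$. Then $\psi$ factors through multiplication.*

*Proof.* By Lemma 4.2, the truncation $\tau_{<D}\mathcal F_m$ has depth at least
$$\min_{d<D}\big(d+(m-\beta d)/c\big)\ge D+4.$$
Together with (4.1), this shows that $\tau_{\ge D}\mathcal F_m$ has depth $\ge D+3$.

Let $\delta\subset P_m$ be the curve of divisors supported at one point. The local cohomology sheaves of $\tau_{\ge D}\mathcal F_m$ along $\delta$ then vanish in degrees $\le D+1$. Hence those of its lowest cohomology sheaf $\mathcal M^D_m$ vanish in degrees $0$ and $1$. So
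$$\Gamma(P_m,\mathcal M_m^D)\ \cong\ \Gamma(P_m\setminus\delta,\mathcal M_m^D).\tag{4.2}$$
By Lemma 2.2, the left side is $M_{m,D}^\vee$. A linear form that kills all products restricts to zero on the right. This proves (1).

For (2), we may assume that $\psi$ takes values in $F$. For $r\ge2$, consider the forms
$$u_1\otimes\cdots\otimes u_r\mapsto\psi(u_1\otimes u_2\cdots u_r).$$
For $r\ge3$ this value also equals $\psi(u_1u_2\otimes u_3\cdots u_r)$. So the forms are graded symmetric and compatible with multiplying two factors. They are gauge invariant because multiplication and $\psi$ are. They therefore define a section on $P_m\setminus\delta$, which extends by (4.2). ∎

*Proof of Theorem 4.1.* (1) Suppose $M_d$ is finitely generated for all $d<D$. Then each such $N_d$ is finite over $F[z_1,\dots,z_p]$, so the hypothesis of Lemma 4.3 holds for some $\beta$. Hence $M_D$ is generated over $M_0$ by finitely many weights and by the products $M_dM_{D-d}$ with $0<d<D$. These are finitely generated modules.

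(2) Put $\overline M=M/zM$. Let $Z$ be the kernel of $z$, with its weights increased by $\kappa$. Since $z$ commutes with $H$, it is bijective in a given bidegree of $M$ exactly when it is bijective in that bidegree of $N$. In particular, $\overline M_0$ and $Z_0$ vanish in weights $>c$.

Take $\beta=12c$. We prove by induction on $D\ge1$ that $\overline M_D$ and $Z_D$ vanish in weights $>\beta D-3c$. The inductive hypothesis makes Lemma 4.3 available for $m\ge\beta D-7c$.

By Lemma 4.3(1), $\overline M_D$ is spanned by $\overline M_0$-multiples of elements of weight $<\beta D-7c$, and by the products $\overline M_d\overline M_{D-d}$ with $0<d<D$. Therefore
$$\overline M_D\ \text{ vanishes in weights }>\beta D-6c.\tag{4.3}$$

Now let $m>\beta D-4c$, and write $(m,D)$ as a sum of two or three bidegrees. By (4.3) and the inductive hypothesis, $\overline M$ vanishes in at least one of them. So we can define a map $\psi$ on $(M_+\otimes M_+)_{m,D}$, with values in $M/(M_+\ker z)$, by
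$$\psi(zu\otimes v)=uv,\qquad\psi(u\otimes zv)=uv.$$
The ambiguity in dividing a factor by $z$ lies in $M_+\ker z$. The two formulas agree when both apply.

This map is graded symmetric, and it is gauge invariant by (G1). It satisfies $\psi(uv\otimes w)=\psi(u\otimes vw)$, since one of $u,v,w$ is divisible by $z$. By Lemma 4.3(2), it factors through multiplication. If $v\in M_{m-\kappa,D}$ and $zv=0$, then $\psi(z\otimes v)=0$, which says that $v\in M_+\ker z$.

Thus the $\overline M$-module $Z$ needs no generators of degree $D$ and weight $>\beta D-4c$. Its generators of degree $D$ contribute to $Z_D$ in weights at most $\beta D-3c$. Those of degree $0$ contribute in weights at most $\beta D-5c$, by (4.3). The others contribute in weights at most $\beta D-6c$. This completes the induction. ∎

## 5. Polynomial coefficients

Put $\overline W_m=W_m/\ell W_m$. A functor on finite-dimensional $F$-vector spaces is *polynomial of degree $\le r$* if its $(r+1)$-st cross effect vanishes. We apply such functors to sheaves stalkwise.

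**Proposition 5.1.** *Fix a polynomial functor $\Phi$ and a degree $d$. For all large $m$, the map $\mathrm{sp}$ is an isomorphism on $H_d(U_m;\Phi(\overline W_m\oplus\mathcal B_m))$.*

*Proof.* We must show that the homology of the cone of $\mathrm{sp}$ vanishes in each fixed degree for large $m$.

If $\Phi$ has degree $r$, its $r$-th cross effect is multi-additive. Since $F$ is a prime field, it is a finite sum of copies of the tensor product. The fold map therefore gives a map from a finite sum of $r$-th tensor powers to $\Phi$, with cokernel of degree $<r$ and kernel of degree $\le r$. Induction on $r$, and then on the homological degree, reduces us to tensor powers.

The sheaf $\overline W_m$ is an extension of $F$ by $H^1_c(C_u,F)$. So it suffices to treat $H^1_c(C_u,F)^{\otimes p}\otimes\mathcal B_m^{\otimes p'}$ for fixed $p$ and $p'$.

Let $Y$ be the fibre product over $X_m$ of $p$ copies of $C$ and $p'$ copies of $\mathrm{Br}$. Let $Y^\circ$ be its part over $U_m$. The homology in degree $d$ is the summand of $H_c^{4m+p-d}(Y^\circ,F)$ on which each of the $p$ hyperelliptic involutions acts by $-1$.

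Let $\nu$ be the finite map to $X_m$ from the singular locus (2.1). Exterior multiplication by the constant section gives a resolution
$$0\to j_!F\to F\to\nu_*F\to\wedge^2\nu_*F\to\cdots.$$
Pull it back to $Y$ and truncate it at position $J$. For large $m$, the remainder is supported in codimension $\ge J$ in both fibres, since $J$ singular points impose $3J$ independent conditions and depend on $2J$ parameters. The remainder therefore contributes only in degrees $\le4m+2p-J$. Take $J>p+d+1$. It is now enough to show that $\mathrm{sp}$ is an isomorphism for each of the first $J$ terms.

The $i$-th term computes the compactly supported cohomology, with sign coefficients, of the space of points of $Y$ with $i$ unordered distinct singular points. By the Hochschild–Serre spectral sequence, we may order those points and use constant coefficients. Replace each marked branch point by the ramification point above it. This changes the space by a universal homeomorphism.

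Stratify by coincidences among all the marked points and among their $x$-coordinates. Above each $x$-coordinate that occurs, the marks have one of the following types.

| Marks above $x$ | Parameters | Conditions on $(a,b)$ |
|---|---|---|
| one point, marked as singular | $y$ | the three equations (2.1) |
| one point, marked as ramified but not as singular | $y$ | the first two equations (2.1) |
| one point, with neither mark | $y$ | $b(x)=y^2+a(x)y$ |
| two distinct points | $y\ne y'$ | $a(x)=-y-y'$ and $b(x)=-yy'$ |

For large $m$, Hermite interpolation shows that these affine-linear conditions are independent in every characteristic. Up to nilpotents, each stratum is therefore an affine-space bundle over a product of ordered configuration spaces of $\mathbb A^1$. Such a product has a relative normal crossings compactification over $\mathbb Z$. So $\mathrm{sp}$ is an isomorphism on each stratum. ∎

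## 6. Comparing the two characteristics

From now on, $M$ denotes the algebra for $G=A$. We use the following classification, due to Edmonds [Ed]; see also [Zi].

**(O)** Let $A'$ be a finite abelian group killed by $n$. For large $m$, the $\mathrm{Sp}_{2m}(\Lambda)$-orbits of surjections $\Lambda^{2m}\to A'$ correspond bijectively to the elements of $\wedge^2A'$. The invariant of a surjection is the image of the symplectic bivector.

For a subgroup $B\subset A$, define a homomorphism $\varepsilon_B:M_0\to F$ by sending $[v]$ to $1$ if $v\in W_m\otimes B$, and to $0$ otherwise.

**Lemma 6.1.** *Let $\varphi:M_0\to\overline F$ be a homomorphism that is nonzero in some positive weight. After translation by an element of $A$, it equals $\lambda^m\varepsilon_B$ in weight $m$, for some $B$ and some $\lambda\ne0$. In particular $\dim M_0=1$.*

*Proof.* For $v\in W_m\otimes A$ with $m\ge1$, the set $\gamma(v)=\{\langle v,w\rangle:\rho(w)=1\}$ is a coset in $A$. Translating $v$ translates this coset. We have $\gamma(v)\subset B$ exactly when $v\in W_m\otimes B$. Writing orthogonal sums as products, we also have $\gamma(vv')\supset\gamma(v)\cup\gamma(v')$.

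Choose $v_0$ of positive weight with $\varphi(v_0)\ne0$ and with $\gamma(v_0)$ as large as possible. After translating, $\gamma(v_0)$ is a subgroup $B$. By maximality, $\varphi(v)=0$ unless $v\in W_m\otimes B$.

Let $v,v'\in W_m\otimes B$. Paired with $\rho$, the elements $v^nv_0^J$ and $v'^nv_0^J$ define surjections onto $B\oplus\Lambda$. Their invariants in $\wedge^2(B\oplus\Lambda)$ agree, because the invariant is additive and is killed by $n$. For large $J$, (O) puts the two elements in one orbit of the stabilizer of $e$.

Hence $\varphi(v)^n=\varphi(v')^n$. Since $n$ is a power of the characteristic of $F$, we get $\varphi(v)=\varphi(v')$. Take $v'=0$, and let $\lambda$ be the value of $\varphi$ on the zero element of $W_1\otimes A$. ∎

**Theorem 6.2.** *The map $\mathrm{sp}:M_{m,d}^{k}\to M_{m,d}^{K}$ is an isomorphism for $m>c(12d+1)$.*

*Proof.* By Lemma 6.1, Theorem 4.1(2) applies in both characteristics, with the same $z$. So it suffices to prove the assertion for fixed $d$ and all large $m$.

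The kernel and cokernel of $\mathrm{sp}$ in degree $d$ are finite $M_0$-modules. Their common annihilator is a homogeneous ideal, stable under translation by $A$. By Lemma 6.1, it suffices to find, for each $B$, a homogeneous element $u$ of this ideal with $\varepsilon_B(u)\ne0$. The two modules are then supported at the origin, so they vanish in large weights.

*Step 1: a filtration.* Choose a composition series $A=A_0\supset\cdots\supset A_r=0$ with $A_s=B$, and put $w_i=(\ell+1)^i$. Give $L_m=F[W_m\otimes A]$ the decreasing filtration by ideals generated multiplicatively by the rule
$$[v]-1\in\mathrm{Fil}^{w_i}\quad\text{for }v\in W_m\otimes A_i.$$
This filtration is finite, functorial in $W_m$, and compatible with direct sums.

Write $T(\overline W)=\mathrm{Sym}(\overline W)/(w^\ell:w\in\overline W)$. Since $([v]-1)^\ell=[\ell v]-1$ and $w_{i+1}>\ell w_i$, there is a surjection $T(\overline W_m)^{\otimes r}\to\mathrm{gr}\,L_m$. The dimensions agree, so
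$$\mathrm{gr}\,L_m=T(\overline W_m)^{\otimes r}=F[W_m\otimes\alpha_\ell^r].$$
Let $M'$ be the algebra of §3 for $G=\alpha_\ell^r$.

Let $y\in M'_{1,0}$ be the class of an element that generates the top degree in the first $s$ factors and equals $1$ in the others. Its filtration degree is $\sigma=2(\ell-1)\sum_{i<s}w_i$.

The form $\varepsilon_B$ factors through $F[W_m\otimes A/B]$, where it is the coefficient of $[0]$. The last nonzero filtration step of that algebra has index $\sigma m$, and it is spanned by the sum of all group elements. Hence $\varepsilon_B$ kills $\mathrm{Fil}^{\sigma m+1}L_m$ and is nonzero on a lift of $y$.

*Step 2: $\mathrm{sp}$ is an isomorphism on $M'[y^{-1}]$.* Decompose $T(\overline W_m)^{\otimes r}$ by codegree in the first $s$ factors and by degree in the others. Multiplication by $y$ preserves these $r$ indices. The codegree $j$ part of $T(\overline W_m)$ is
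$$T^j(\overline W_m)^\vee\cong T^j(\overline W_m^\vee)^\vee,$$
by the multiplication pairing and the symplectic form. This is a polynomial functor of $\overline W_m$ that does not depend on $m$.

Fix the $r$ indices and the exterior degree in $\mathcal T_m$. The coefficient sheaf is then a direct summand of $\Phi(\overline W_m\oplus\mathcal B_m)$ for a fixed polynomial functor $\Phi$. Proposition 5.1 proves the claim.

*Step 3: deforming back.* Form the Rees algebra with
$$\widetilde M_d=\bigoplus_{m\ge0,\ j\in\mathbb Z}H_d(U_m;\mathrm{Fil}^jL_m\otimes\mathcal T_m)\,t^{-j}.$$
The ring $R=\widetilde M_0$ is the same in both characteristics. It is generated over $F[t]$ in weight $1$, so it is noetherian. We have $\widetilde M[t^{-1}]=M[t^{\pm1}]$. By Lemma 3.1 there are exact sequences of $R$-modules, compatible with $\mathrm{sp}$,
$$0\to\widetilde M_d/t\widetilde M_d\to M'_d\to\ker(t\mid\widetilde M_{d-1})\to0.\tag{6.1}$$
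Theorem 4.1(1), applied to $M'$, shows that $\widetilde M_d/t\widetilde M_d$ is finitely generated. In each weight the index $j$ is bounded above, so $\widetilde M_d$ is finitely generated too.

By Step 1, the rule $ut^{-j}\mapsto\varepsilon_B(u)t^{\sigma m-j}$, for $u$ of weight $m$, is a homomorphism $R\to F[t]$. Let $\mathfrak p$ be the preimage of $(t)$. It contains $t$ and does not contain a lift of $y$. Localize at $\mathfrak p$. By Step 2, $\mathrm{sp}$ is then an isomorphism on every $M'_d$.

We show by induction on $d$ that $\mathrm{sp}$ is an isomorphism on $(\widetilde M_d)_{\mathfrak p}$. The inductive hypothesis and (6.1) give an isomorphism modulo $t$. So $\mathrm{sp}$ is surjective by Nakayama's lemma. The sequence (6.1) in degree $d+1$ shows that it is also surjective on the kernels of $t$. By the snake lemma, $t$ acts surjectively on $\ker(\mathrm{sp})$. A second use of Nakayama's lemma gives $\ker(\mathrm{sp})=0$.

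Thus, before localizing, the kernel and cokernel of $\mathrm{sp}$ on $\widetilde M_d$ are killed by a bihomogeneous element $ut^{-j}\notin\mathfrak p$. Setting $t=1$ gives the required $u$. ∎

### The isomorphism in Theorem A

Put $m=g+1$. Let $\Delta^i(Y,\mathcal E)$ be the $i$-th cohomology of the fibre of the map of complexes underlying (1.1). For a sheaf $\mathcal E$, it vanishes when $i<0$. Consider the range
$$m>c\big(12(i+h)+1\big).\tag{6.2}$$
The sheaf $\mathcal B_m^{\otimes h}$ is a summand of $\wedge^h(\mathcal B_m^{\oplus h})$, and $c$ does not depend on $h$. So Theorem 6.2 shows that $\Delta^i(U_m,F[W_m\otimes A]\otimes\mathcal B_m^{\otimes h})=0$ in the range (6.2).

The sheaf $F[e^\perp\otimes A]$ is a summand of $F[W_m\otimes A]$. It is free over $F[A]$, with coinvariants $F[V\otimes A]$. So $F[V\otimes A]$ has a left resolution by sums of copies of it. Hence the same vanishing holds on $U_m$ for
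$$\mathcal D_h=F[V\otimes A]\otimes\mathcal B_m^{\otimes h}.$$
This sheaf is defined on $\mathcal H_g$.

Let $\mathcal P\to\mathcal H_g$ be the quotient of the universal curve by its involution. It is an étale-locally trivial $\mathbb P^1$-bundle. Let $\mathcal P^\circ$ be the complement of the branch divisor. By the normal form of §2, the stack of curves with a marked unramified point is $[U_m/\mathrm{Aff}_1]$. This stack is an étale double cover of $\mathcal P^\circ$. The two descent spectral sequences give $\Delta^i(\mathcal P^\circ,\mathcal D_h)=0$ in the range (6.2).

Localization along the branch divisor and duality for $\mathcal P\to\mathcal H_g$ give an exact sequence
$$\Delta^{i-2}(\mathcal H_g,\mathcal D_{h+1})\to\Delta^i(\mathcal P,\mathcal D_h)\to\Delta^i(\mathcal P^\circ,\mathcal D_h).$$
Because $\ell$ is odd, the relative canonical class splits the direct image of $F$ from $\mathcal P$. So $\Delta^i(\mathcal H_g,\mathcal D_h)$ is a summand of the middle term. If $(i,h)$ satisfies (6.2), then so does $(i-2,h+1)$. Induction on $i$ gives $\Delta^i(\mathcal H_g,\mathcal D_h)=0$ throughout (6.2).

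Take $h=0$. The fibre of specialization on the cohomology of $\mathcal H_g(A)$ is then acyclic in a linear range of degrees, with coefficients $F$. Dévissage gives the same range for every $\mathbb Z/\ell^j$. Passing to the limit gives the isomorphism for $\mathbb Z_\ell$. ∎

## 7. Class groups

Let $\Omega_m\subset\mathbb A^{3m+2}_{\mathbb F_2}$ be the space of pairs of binary forms $(a,b)$, of degrees $m$ and $2m$, that define smooth curves. By [Be, Theorem 4.2], $\Omega_{m,k}\to\mathcal H_{g,k}$ is a torsor under a connected linear group.

**Proposition 7.1.** *There is a constant $c'$, depending only on $A$, such that $H^i(Y_k,\mathcal L)=0$ for $m\ge c'(i+1)$ in each of these cases:*

- *$Y=U_m$, and $\mathcal L$ is a summand of $\mathbb Q_\ell[W_m\otimes A]$ without invariants;*
- *$Y=\mathcal H_g$ or $\Omega_m$, and $\mathcal L$ is a summand of $\mathbb Q_\ell[V\otimes A]$ without invariants.*

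*Proof.* Consider the pointed Hurwitz space of $A\rtimes\{\pm1\}$-covers of the complex affine line with $p$ branch points, whose local monodromies are involutions. Landesman and Levy [LL, §1.4] prove that each of its components has the same rational $H_i$ as $\mathrm{Conf}_p$, once $p$ exceeds a linear function of $i$ that depends only on $A$.

For $p=2m$, this space is the cover $W_m\otimes A$. That gives the first case over $K$.

For $p=2g+1$, the space surjects onto the cover $V\otimes A$ of $\mathrm{Conf}_{2g+1}$. The stack of complex hyperelliptic curves with a marked Weierstrass point is a quotient of $\mathrm{Conf}_{2g+1}$ by a connected group, and it is finite étale over $\mathcal H_g$. Descent and transfer give the vanishing for $\mathcal H_g$ over $K$.

The monodromy groups agree in the two characteristics, so the isomorphisms of §6 respect these summands. This gives the vanishing over $k$. The case of $\Omega_m$ follows from the Leray spectral sequence. ∎

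Over $\mathbb C$, the stack $\mathcal H_g$ has the rational cohomology of a point. So this proof also gives the finiteness assertion of Theorem A, after enlarging $C_A$.

We next bound the unstable cohomology, working directly in characteristic $2$.

**Lemma 7.2.** *Fix $r$. The covers $V^r$ of $\Omega_{m,k}$ and $(W_m/\Lambda e)^r$ of $U_{m,k}$ have total compactly supported $\mathbb Q_\ell$-Betti number at most $C_0^m$, where $C_0$ depends only on $n$ and $r$.*

*Proof.* Wan and Zhang [WZ, §1.1] prove that a closed subvariety of $\mathbb A^p$ defined by equations of degree $\le d$ has total compactly supported Betti number less than $3(24d+12)^p$. We reduce to this bound with $p=O(m)$ and $d=O(1)$.

Stratify the base by the degree of $a(x)$. By (2.1), the affine curve is smooth exactly when $a$ and $a'^2b+b'^2$ are coprime. Express this by adjoining the inverse of the leading coefficient of $a$, and the coefficients of the unique Bézout identity in which the multiplier of $a'^2b+b'^2$ has degree less than $\deg a$. On each stratum, smoothness at infinity is either automatic or the nonvanishing of one polynomial of degree at most $3$. So each stratum is defined by equations of bounded degree in $O(m)$ variables.

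By Kummer theory, a point of $W_m/\Lambda e$ is an integer $0\le j<n$ together with a line bundle $\mathcal N$ on $\overline C$ satisfying $\mathcal N^n\cong\mathcal O(j\infty_+-j\infty_-)$. Points of $V$ correspond to $j=0$.

Let $\pi:\overline C\to\mathbb P^1$ be the double cover. Stratify further by $j$ and by the splitting type of $\pi_*\mathcal N$. Its two summands have degrees in $[-m,0]$. For a fixed type, $\mathcal N$ is given by the matrix of multiplication by $y$. This is a $2\times2$ matrix of polynomials of degree $O(m)$, with trace $-a$ and determinant $-b$.

An isomorphism $\mathcal N^n\cong\mathcal O(j\infty_+-j\infty_-)$ is the same as a nonzero map
$$(\pi_*\mathcal N)^{\otimes n}\to\pi_*\mathcal O(j\infty_++j\infty_-)=\mathcal O(j)\oplus\mathcal O(j-m)$$
that commutes with $y$ in each of its $n$ arguments and vanishes to order $2j$ at $\infty_-$. These are equations of bounded degree in $O(m)$ variables. The requirement that the map be nonzero removes a closed subvariety of the same kind.

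Do this for each of the $r$ classes. We get polynomially many strata. Each carries a torsor whose total Betti number is at most exponential in $m$. Its structure group, given by changes of splitting and scaling of the maps, is connected and linear, of dimension $O(m)$ and bounded rank.

The spectral sequence for the map from the stratum to the classifying stack of this group bounds the Betti numbers of the stratum by those of the torsor, up to a polynomial factor in $m$. Summing over the strata proves the lemma. ∎

The Fourier transform identifies $\overline{\mathbb Q}_\ell[e^\perp\otimes A]$ with $\overline{\mathbb Q}_\ell[(W_m/\Lambda e)\otimes A^\vee]$. Embedding $A$ and $A^\vee$ in $\Lambda^r$ therefore gives exponential bounds for the covers $V\otimes A$ and $e^\perp\otimes A$.

*Proof of Theorem B.* By Artin–Schreier theory, an extension of genus $g$ has conductor $2D$ with $\deg D=m=g+1$. For each $D$ there are $|\mathcal O_D^\times|$ possible collections of polar parts, and each gives two extensions. Summing over $D$, there are $2(q^{2m}-q^{2m-2})$ extensions in all. Of these, $q^{2m}-q^{2m-1}$ are split at $\infty$, and equally many are inert.

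The split extensions correspond bijectively to the points of $U_m(\mathbb F_q)$. The inert ones are their constant quadratic twists. Every extension is represented by the same number of points of $\Omega_m(\mathbb F_q)$.

Let $Y$ be $U_m$ or $\Omega_m$. Let $Y'\subset V\otimes A$ be the cover that classifies surjections from the $\ell$-adic Tate module of the Jacobian onto $A$. The $\ell$-part of $\mathrm{Pic}^0(E)$ is the group of Frobenius coinvariants of that Tate module. So the rational points of $Y'$ above a point representing $E$ are the elements of $\mathrm{Sur}(\mathrm{Pic}^0(E),A)$.

By Lemma 2.3 and (O), for large $m$ the geometric components of $Y'$ are indexed by $(\wedge^2A)(-1)$. Exactly $\omega$ of them are fixed by Frobenius.

Split the permutation sheaf of $Y'\to Y$ into its geometrically constant part and a complement $\mathcal L$. The constant part contributes $\omega\,|Y(\mathbb F_q)|$ to the trace formula. By Proposition 7.1 and duality, $H_c^{2\dim Y-i}(Y_k,\mathcal L)$ vanishes for $i\le m/c'-1$. Deligne's bound on weights and Lemma 7.2 give
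$$\Big|\,|Y'(\mathbb F_q)|-\omega\,|Y(\mathbb F_q)|\,\Big|\ \le\ C_0^m\,q^{\dim Y-(m/c'-1)/2}.\tag{7.1}$$
Take $q_0=C_0^{4c'}$ and $\theta=1/(4c')$. This proves (1) for the full family and for the split family.

The constant quadratic twist replaces Frobenius on $V$ by its negative. This changes neither the weights nor the action on components, so (1) holds for the inert family. The ramified family has proportion $1/(q+1)$, and (1) follows for it by subtraction.

If $\infty$ is inert or ramified, then $\mathrm{Cl}(\mathcal O_E)$ and $\mathrm{Pic}^0(E)$ have the same odd part. This proves (2) in those cases.

Finally, suppose $\infty$ is split. Let $Y''\subset e^\perp\otimes A$ be the preimage of $Y'$. Its rational points classify geometrically connected $A$-torsors on $\overline C$ trivialized at $\infty_\pm$. By class field theory, each element of $\mathrm{Sur}(\mathrm{Cl}(\mathcal O_E),A)$ gives exactly $|A|$ such points.

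For every $v\in V$, the group $\Gamma_m$ contains an element acting on $e^\perp$ by $w\mapsto w+\langle v,w\rangle e$. These elements act transitively on the lifts of a surjection. Hence $Y''$ and $Y'$ have the same set of geometric components, and (7.1) holds for $Y''$ as well. Dividing by $|A|$ completes the proof. ∎
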